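\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bM}{\partial M}
\newcommand{\PDO}{$\Psi$DO}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}

\title{Boundary control of waves in the critical time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study exact boundary controllability of the wave equation in the geometric control time $T_*$ itself, the endpoint left out by the theorem of Bardos, Lebeau and Rauch. For control on the whole boundary of a strictly convex domain or of a simple manifold, we give a complete answer. Controllability always holds in odd dimensions. In even dimensions it holds if and only if no diameter is degenerate, in an explicit second order sense. When it fails, the cost of control in time $T_*+\eps$ has exact order $\log(1/\eps)$. For control on a part of the boundary, we prove a corresponding criterion, involving a Maslov index, under a regularity assumption on the longest rays.
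\end{abstract}

\maketitle

\section{Introduction}
Our goal is to decide whether waves can be controlled from the boundary in the shortest time allowed by geometric optics. For a string this is elementary, and the answer is yes. In higher dimensions, the role of a critical time goes back to Russell \cite{Ru}. Graham and Russell \cite{GR} controlled the ball in any time greater than its diameter, and the multiplier method gives strict inequalities of the same kind in general domains \cite{Li,Ko}. Bardos, Lebeau and Rauch \cite{BLR} identified the threshold $T_*$ as the longest time for which a ray can avoid the control region, see also \cite{BG}. Exact controllability holds for $T>T_*$ and, apart from exceptional configurations, fails for $T<T_*$. These results do not decide the case $T=T_*$. The same gap remains in recent sharp time results for related models, see, e.g., \cite{We}.

The results at $T=T_*$ that we know of rely on separation of variables. Avdonin and Ivanov \cite{AI} studied rotationally symmetric controls of a circular membrane in a time equal to its diameter. In their setting the null controllable states are dense but contain no eigenmode. See also \cite{AIR,Jo}, and \cite{Il} for radial waves in the three-dimensional ball. For interior control on a closed manifold, Laurent and L\'eautaud \cite{LL} estimated the blow-up of the cost as $T$ decreases to the geometric control time. Their lower bound comes from the short time that some rays spend in the control region. It has no analog on the boundary, where one reflection is enough to see a ray.

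Propagation of singularities cannot settle the problem. The only waves in doubt leave the boundary at $t=0$ and come back at $t=T_*$. Whether they are observed depends on their shape within a few wavelengths of those two moments.

Our main idea is to follow the phase which such a wave picks up on its way. The boundary data near $t=0$ and near $t=T_*$ are related by a Fourier integral operator (FIO) which is nearly unitary. We isolate the part $K$ of it that takes data supported in $t<0$ to data supported in $t>T_*$. Depending on a parity, the passage acts on the time profile either as a sign or as a Hilbert transform. In the first case, $K$ vanishes. In the second, $K$ is dominated, to leading order, by the Carleman operator with kernel $1/\pi(t+s)$, whose norm is one, times a curvature factor $\kappa\le1$. Observability fails only if the parity is odd and $\kappa=1$. The waves that escape detection are then averages over many dyadic frequency scales. The Carleman operator plays a similar role in the work of C\^ote, Kenig and Schlag \cite{CKS} on the exterior energy of radial free waves in even dimensions, and our time profiles are of the same type as theirs.

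We now describe the results. Theorem~\ref{thm_full} concerns control on the whole boundary of a simple manifold, or of a strictly convex domain in $\R^n$, with diameter $D$. The wave equation is exactly controllable in time $D$ if and only if $n$ is odd or no diameter is degenerate. In the plane, a diameter is degenerate when the radii of curvature at its ends add up to $D$. Thus every non-circular ellipse is controllable in the critical time, and no smooth strictly convex plane domain of constant width is. In the negative case, the cost in time $D+\eps$ is comparable to $\log(1/\eps)$, and an arbitrarily small amount of extra regularity of the data restores controllability in time $D$. These statements follow from Theorem~\ref{thm_main}, which allows partial data and conjugate points. We do not treat longest rays that are tangent to the boundary, have conjugate ends, or are maximal only because of the edge of the control region. None of this can happen in Theorem~\ref{thm_full}.

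\section{Preliminaries}

\subsection{The model}
Let $(M,g)$ be a smooth compact connected Riemannian manifold with boundary, of dimension $n=m+1\ge2$. As in \cite{BLR}, we assume that no geodesic has a contact of infinite order with $\bM$. Let $P=-\Delta_g+V$ with $V$ smooth and real. After conjugation by a positive function, this includes $-c^2(x)\Delta$, with $g=c^{-2}dx^2$. By a \emph{solution} we mean a solution of
\begin{equation}\label{wave}
(\partial_t^2+P)u=0\quad\text{in }\R\times M,\qquad u|_{\R\times\bM}=0 .
\end{equation}
We write $Nu=\partial_\nu u|_{\R\times\bM}$, where $\nu$ is the outer unit normal. We observe $Nu$ on a non-empty open set $\Gamma\subset\bM$.

\subsection{Function spaces}
Let $\Lambda=(1-\Delta_g)^{1/2}$, with Dirichlet conditions. For $-1\le\alpha\le0$ set
\[
\|u\|_\alpha^2=\|\Lambda^{1+\alpha}u(0)\|^2+\|\Lambda^{\alpha}\partial_tu(0)\|^2 .
\]
Norms without subscripts are $L^2$ norms, and $\|u\|_0$ is the energy norm. Replacing $t=0$ by another time in a bounded interval gives uniformly equivalent norms. We have
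\begin{equation}\label{trace}
\|\phi Nu\|_{H^\alpha}\le C\|u\|_\alpha,\qquad \phi\in C_0^\infty(\R\times\bM),\quad -1\le\alpha\le0 ,
\end{equation}
see \cite{LLT}. Let $\cC(T)\le\infty$ be the best constant in the observability inequality
\[
\|u\|_0\le\cC(T)\,\|Nu\|_{L^2((0,T)\times\Gamma)}
\]
for solutions of finite energy. By duality \cite{Li}, $\cC(T)<\infty$ if and only if every state in $L^2\times H^{-1}$ can be steered to rest in time $T$ by a Dirichlet control in $L^2((0,T)\times\Gamma)$. The cost of this control is comparable to $\cC(T)$.

\subsection{Critical rays}
A \emph{ray} is a generalized bicharacteristic \cite{MS}, parametrized by $t$. It is \emph{seen} at time $t$ if it is then over $\Gamma$ at a nondiffractive point in the sense of \cite{BLR}. Transversal reflections and gliding points are nondiffractive. Let $T_*$ be the supremum of the lengths of the open intervals during which some ray is not seen. We assume $T_*<\infty$. A ray is \emph{critical} if it is not seen for $0<t<T_*$. Being seen during a given open interval is an open condition, so the set of critical rays is compact and non-empty.

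Suppose that a critical ray $\gamma$ meets $\bM$ only transversally for $0\le t\le T_*$. Its unseen interval cannot be enlarged, so its ends $y_0=\gamma(0)$ and $x_0=\gamma(T_*)$ lie in $\Gamma$. Its intermediate reflection points lie outside $\Gamma$. Suppose also that the ends are not conjugate along $\gamma$. Then each pair $(x,y)\in\Gamma\times\Gamma$ close to $(x_0,y_0)$ is joined by a unique broken geodesic close to $\gamma$. Its length $d(x,y)$ is smooth, and the mixed Hessian $d_{xy}$ is invertible. If $\theta_x$, $\theta_y$ are its angles with the normals at the ends, then $|\partial_xd|=\sin\theta_x$ and $|\partial_yd|=\sin\theta_y$.

\begin{definition}\label{def1}
A critical ray is \emph{regular} if it has the two properties above and $d$ has a local maximum at $(x_0,y_0)$. Let $\mu$ be the number of points on it conjugate to $y_0$, counted with multiplicity. The ray is \emph{odd} if $m+\mu$ is odd. It is \emph{degenerate} if the $2m\times2m$ Hessian of $d$ at $(x_0,y_0)$ has rank $m$.
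\end{definition}

The local maximum property is automatic if $\gamma$ has no reflection point on $\partial\Gamma$, since the nearby broken geodesics are then unseen too. In that case, $\cC(T)=\infty$ for $T<T_*$ by \cite{BLR}. The rank in the definition is never less than $m$, because $d_{xy}$ is invertible.

\emph{From now on, all critical rays are assumed to be regular.} Let $\cD$ be the compact set of their pairs of ends $(x_0,y_0)$. Since $\nabla d=0$ on $\cD$, a critical ray is normal to $\bM$ at both ends, and it is determined by either of them. Taking time reversal into account, we see that $\cD$ is the graph of a homeomorphism of a compact set $X\subset\Gamma$ onto itself. The local functions $d$ therefore patch to one function on a neighborhood $W$ of $\cD$, and $\mu$ is locally constant there. Set
\[
q=T_*-d\ge0 .
\]
The maps $(x,y)\mapsto(y,\partial_yd)$ and $(x,y)\mapsto(x,\partial_xd)$ are local diffeomorphisms, injective on $\cD$. For small $W$, they are diffeomorphisms of $W$ onto their images. We always take $W$ relatively compact in a fixed neighborhood where all this holds. Hessians, determinants and integrals refer to the metric of $\bM$.

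\begin{lemma}\label{lem_kappa}
If $W$ is small enough, then $q_{xx}$ and $q_{yy}$ are uniformly positive definite on $W$, and
\begin{equation}\label{kappa}
|\nabla q|^2\le Cq,\qquad
\kappa:=\frac{|\det q_{xy}|^{1/2}}{(\det q_{xx}\det q_{yy})^{1/4}}\le1+Cq^{1/3}.
\end{equation}
At a point of $\cD$, we have $\kappa=1$ if and only if the ray is degenerate.
\end{lemma}

\begin{proof}
On $\cD$, the Hessian of $q$ is non-negative. If $q_{xx}v=0$, then $(v,0)$ is in its kernel, so $q_{yx}v=0$ and $v=0$. Thus $q_{xx}>0$, and similarly $q_{yy}>0$. Non-negativity of the Hessian means that $A=q_{xx}^{-1/2}q_{xy}q_{yy}^{-1/2}$ has norm at most one. Hence $\kappa^2=|\det A|\le1$. Equality holds exactly when $A$ is orthogonal, that is, when the rank is $m$.

The first inequality in \eqref{kappa} holds for any smooth non-negative function. For the second one, add the Taylor expansions of $q$ at distance $h$ in the unit directions $\pm v$. This gives $0\le2q+h^2\nabla^2q(v,v)+Ch^3$. With $h=q^{1/3}$, or $h\to0$ where $q=0$, we get $\nabla^2q+Cq^{1/3}\,\mathrm{Id}\ge0$. Now apply the determinant inequality just proved to this matrix.
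\end{proof}

\section{Uniqueness and localization to the critical rays}
Set
\[
\cO(u)=\|Nu\|_{L^2((0,T_*)\times\Gamma)},\qquad \cR(u)=\cO(u)+\|u\|_{-1/2}.
\]

\subsection{Uniqueness}
Unique continuation reaches all but finitely many points in the critical time.

\begin{lemma}\label{lem_uniq}
If $\|u\|_{-\alpha}<\infty$ for some $0\le\alpha<1/2$, and $Nu=0$ on $(0,T_*)\times\Gamma$, then $u=0$.
\end{lemma}

\begin{proof}
By Tataru's theorem \cite{Ta}, applied after mollifying in $t$, we have $u=0$ where $|t-T_*/2|+\dist(x,\Gamma)<T_*/2$. So the Cauchy data at $t=T_*/2$ are supported in the compact set $Z=\{\dist(x,\Gamma)\ge T_*/2\}$. Every ray which is over $Z$ at time $T_*/2$ is critical. Critical rays are not tangent to $\bM$, so $Z\cap\bM=\emptyset$. If two points of $Z$ were joined by a short geodesic, the ray containing it would be unseen for a time longer than $T_*$. Hence $Z$ is finite. No non-zero element of $H^{-\alpha}$ has finite support.
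\end{proof}

\subsection{Localization}
Let $0<\delta<1/4$ be so small that, for $|t|\le3\delta$ and $|t-T_*|\le3\delta$, the critical rays meet $\bM$ only at their ends. We will decrease $\delta$ later. Fix $\phi\in C_0^\infty((-\delta,\delta)\times\Gamma)$ with $0\le\phi\le1$ and $\phi=1$ near $\{0\}\times X$. Set
\[
F=\phi Nu,\qquad G(t,x)=\phi(t-T_*,x)Nu(t,x),\qquad F_\pm=\one_{\pm t>0}F .
\]
The observed parts satisfy
\begin{equation}\label{seen}
\|F_+\|\le\cO(u),\qquad\|\one_{t<T_*}G\|\le\cO(u).
\end{equation}
The ends of the critical rays form the conic sets
\[
\Sigma_0=\{(0,y;\tau,0):\ y\in X,\ \tau\ne0\},\qquad
\Sigma_1=\{(T_*,x;\tau,0):\ x\in X,\ \tau\ne0\}
\]
in $T^*(\R\times\bM)$. Let $\cY$ be the Banach space of solutions with $\|u\|_{-1}+\cO(u)<\infty$.

We use the following result from \cite[Sections 2, 3]{BLR}. If $Nu$ is microlocally in $H^\alpha$ at a nondiffractive point, then $u$ is microlocally in $H^{1+\alpha}$ there, and hence along the whole ray through that point. At the points which lie on no ray, $u$ is microlocally smooth.

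\begin{lemma}\label{lem_loc}\

(a) If $u\in\cY$, then $F$ is microlocally in $L^2$ outside $\Sigma_0$, and $G$ is microlocally in $L^2$ outside $\Sigma_1$. Moreover, $\|\Psi F\|\le C\cR(u)$ for every properly supported pseudodifferential operator (\PDO) $\Psi$ of order $0$ with microsupport disjoint from $\Sigma_0$.

(b) For $0\le\alpha<1/2$, we have $\|u\|_{-\alpha}\le C(\|F\|_{H^{-\alpha}}+\cR(u))$.
\end{lemma}

\begin{proof}
Any $u\in\cY$ is microlocally in $H^1$ off the critical rays. At a boundary point off those rays, cut $u$ off by a tangential \PDO. The result is in $H^1$, vanishes on the boundary, and solves the wave equation with a source in $L^2$. Its normal derivative is in $L^2$ by \cite{LLT}. This proves the first statement in (a). The second one follows from the closed graph theorem on $\cY$.

If also $F\in H^{-\alpha}$, then $u$ is in $H^{1-\alpha}$ along the critical rays as well. Thus $u\in H^{1-\alpha}_{\rm loc}(\R\times M)$, which implies $\|u\|_{-\alpha}<\infty$. The closed graph theorem gives (b).
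\end{proof}

\section{Observability in the critical time}

\begin{theorem}\label{thm_main}
Assume that $T_*<\infty$ and that all critical rays are regular.

(a) For every $0<\alpha<1/2$, all solutions of finite energy satisfy
\begin{equation}\label{weak}
\|u\|_{-\alpha}\le C_\alpha\|Nu\|_{L^2((0,T_*)\times\Gamma)} .
\end{equation}
Moreover, $\cC(T_*+\eps)\le C\log(1/\eps)$ for $0<\eps\le1/2$.

(b) If no critical ray is both odd and degenerate, then $\cC(T_*)<\infty$.

(c) Suppose that some critical ray is odd and degenerate, and has no reflection point on $\partial\Gamma$. Then $\cC(T_*+\eps)\ge c\log(1/\eps)$ for small $\eps>0$, with $c>0$. In particular, $\cC(T_*)=\infty$.
\end{theorem}

By duality, \eqref{weak} says that every state in $H^\alpha\times H^{\alpha-1}$ can be steered to rest in time $T_*$ by an $L^2$ control.

\begin{proof}
We prove (a) and (b) here, in four steps. Part (c) is proved in Section~\ref{sec_fail}.

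(i) In Section~\ref{sec_GO} we fix $\delta$ and construct an operator $K$ on functions supported in $-\delta\le t\le0$. By Lemma~\ref{lem_main} and Lemma~\ref{lem_schur} there,
\begin{equation}\label{two}
\|F_-\|^2\le\|KF_-\|^2+C\cR(u)^2,\qquad
\|KF_-\|^2\le\|F_-\|^2-c\Big\|\frac{F_-}{\log|t|}\Big\|^2 .
\end{equation}
Therefore,
\begin{equation}\label{log}
\Big\|\frac{F_-}{\log|t|}\Big\|\le C\cR(u).
\end{equation}

(ii) For $0<\alpha<1/2$, the dual of Hardy's inequality in $t$ gives $\|F\|_{H^{-\alpha}}\le C\||t|^\alpha F\|$. By \eqref{seen}, \eqref{log} and Lemma~\ref{lem_loc}(b),
\[
\|u\|_{-\alpha}\le C\big(\cO(u)+\|u\|_{-1/2}\big).
\]
If \eqref{weak} failed, there would be $u_j$ with $\|u_j\|_{-\alpha}=1$ and $\cO(u_j)\to0$. By compactness, a subsequence converges in $\|\cdot\|_{-1/2}$ to some $u$ with $\|u\|_{-\alpha}\le1$. The estimate above shows that $u\ne0$. By \eqref{trace}, $Nu=0$ on $(0,T_*)\times\Gamma$, which contradicts Lemma~\ref{lem_uniq}. So \eqref{weak} holds. In particular,
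\begin{equation}\label{RO}
\cR(u)\le C\cO(u).
\end{equation}

(iii) By \eqref{log} and \eqref{RO}, $\|\one_{t<-\eps}F\|\le C\log(1/\eps)\,\cO(u)$. Lemma~\ref{lem_loc}(b) with $\alpha=0$ now gives
\[
\|u\|_0\le C\log(1/\eps)\,\|Nu\|_{L^2((-\eps,T_*)\times\Gamma)} .
\]
A translation in time completes the proof of (a).

(iv) Under the assumption in (b), Lemma~\ref{lem_schur} gives $\|K\|<1$. The first inequality in \eqref{two} then yields $\|F_-\|\le C\cR(u)$. By \eqref{seen}, \eqref{RO} and Lemma~\ref{lem_loc}(b), $\|u\|_0\le C\cO(u)$.
\end{proof}

\section{Geometric optics and the two main lemmas}\label{sec_GO}

\subsection{The transfer operator}
With the convention $\hat b(\tau)=\int e^{-i\tau z}b(z)\,dz$, define the homogeneous distribution $b_\mu$ on $\R$ by
\[
\hat b_\mu(\tau)=\Big(\frac{|\tau|}{2\pi}\Big)^{m/2}e^{i\pi(m+2\mu)\sgn\tau/4}.
\]
Inverting the Fourier transform, we find
\begin{equation}\label{b}
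b_\mu(z)=-c_m\sin\frac{\pi(m+\mu)}2\;z^{-1-m/2}\quad\text{for }z>0,
\qquad c_m=\frac{(m/2)!}{\pi(2\pi)^{m/2}} .
\end{equation}
This is where the parity enters. Writing $z^{-1-m/2}$ as the Laplace transform of $\tau^{m/2}/(m/2)!$, we also get
\begin{equation}\label{carl}
c_m\int_{\R^m}\big(r+|w|^2/2\big)^{-1-m/2}dw=\frac1{\pi r},\qquad r>0 .
\end{equation}

Choose $\chi\in C_0^\infty(W)$ with $0\le\chi\le1$, $\chi=1$ near $\cD$, and $(1-\chi^2)^{1/2}$ smooth. Choose $\zeta\in C_0^\infty(-\delta,\delta)$ with $0\le\zeta\le1$ and $\zeta=1$ near $0$. Set
\begin{equation}\label{B}
Bf(t,x)=\iint\pm(\zeta b_\mu)\big(t-s-d(x,y)\big)\,\chi\,|\det q_{xy}|^{1/2}f(s,y)\,ds\,dy .
\end{equation}
The sign is locally constant on $W$ and is fixed in Lemma~\ref{lem_GO}. Let $B_1$ be the same operator with the extra factor $\rho^{1/2}$ in the integrand, where
\[
\rho=\frac{\cos\theta_x}{\cos\theta_y}.
\]
By \eqref{kappa}, $|1-\rho|\le C_1q$. We take $W$ so small that $\rho\ge3/4$, and $\delta$ so small that $8C_1\delta\le1$.

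Both $B$ and $B_1$ are properly supported FIOs of order $0$. They commute with time translations and are bounded on $L^2$. They are associated with the canonical transformation
\begin{equation}\label{can}
(s,y;\tau,\tau\partial_yd)\longmapsto(s+d,x;\tau,-\tau\partial_xd),
\end{equation}
which maps $\Sigma_0$ onto $\Sigma_1$. We regard functions on $W$ as symbols in $(y,\eta/\tau)$ by means of $\eta=\tau\partial_yd$. Since $d\eta=|\tau|^m|\det q_{xy}|\,dx$, the \PDO s $B^*B$ and $B_1^*B_1$ have principal symbols $\chi^2$ and $\chi^2\rho$.

\begin{lemma}\label{lem_GO}
The sign in \eqref{B} can be chosen so that the following holds.

(a) $\|G-B_1F\|\le C\cR(u)$.

(b) Let the critical ray from $y_0$ have no reflection point on $\partial\Gamma$. Let $Q$ be a compactly supported \PDO\ of order $0$ with microsupport in a small conic neighborhood of the two points $(0,y_0;\pm1,0)$. Then for every $f\in L^2(\R\times\bM)$ there is a solution $u$ of finite energy with
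\[
\|Nu-Qf-B_1Qf\|_{L^2((-\delta,T_*+\delta)\times\Gamma)}\le C\|f\|_{H^{-1}} .
\]
\end{lemma}

\begin{proof}
All reflections involved are transversal, so the usual parametrix applies, see \cite{GM} and \cite[Section 6]{SY}. Modulo a smooth function, it expresses $Nu$ near $\Sigma_1$ as an FIO of order $0$, associated with \eqref{can}, applied to $Nu$ near $\Sigma_0$. We compute its leading term.

Near the starting point, extend $M$ across $\bM$ and extend $u$ by zero. The extension solves the wave equation with source $Nu\,\delta_{\bM}$. The wave leaving the boundary is therefore, microlocally,
\[
v(t,x)=\iint E(t-s,x,y)F(s,y)\,ds\,dy .
\]
Here $E$ is the part of the forward fundamental solution carried by our broken geodesics, with the Dirichlet condition at the intermediate reflections. The ends are not conjugate, so $E$ is conormal to $t=d(x,y)$ near the arrival. For $x,y\in\bM$, its leading term is given by the van Vleck formula
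\[
\hat E(\tau,x,y)\sim\pm\frac{\hat b_\mu(\tau)}{2i\tau}
\left(\frac{|\det d_{xy}|}{\cos\theta_x\cos\theta_y}\right)^{1/2}e^{-i\tau d(x,y)} .
\]
Without reflections and conjugate points, this is the first term of the Hadamard parametrix \cite[Section 17.4]{H}. Each reflection contributes a factor $-1$, and each conjugate point a Maslov factor $e^{i\pi\sgn\tau/2}$, see \cite{GM}.

At the arrival, the incident and the reflected waves have opposite Dirichlet data. Their Neumann data are then equal to leading order, because the incoming and the outgoing Dirichlet-to-Neumann maps have opposite principal symbols \cite[Section 6]{SY}. So $Nu=2\partial_\nu v$ to leading order, and $\partial_\nu$ acts on the phase as $-i\tau\cos\theta_x$. This gives the amplitude of $B_1$. In other words, near $\Sigma_1$, $G-B_1F$ is an FIO of order $-1$ applied to $F$, plus a smooth function.

Let $u\in\cY$. Then $F\in H^{-1}$ by \eqref{trace}, so $G-B_1F$ is in $L^2$ near $\Sigma_1$. Away from $\Sigma_1$, both $G$ and $B_1F$ are in $L^2$ by Lemma~\ref{lem_loc}(a). The closed graph theorem proves (a).

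For (b), construct the parametrix for $-2\delta<t<T_*+2\delta$ with Neumann data $Qf$ near $t=0$. It solves \eqref{wave} up to smoothing operators applied to $f$, and we remove those errors by solving a mixed problem. The intermediate reflections take place away from $\bar\Gamma$, so their contribution on $\Gamma$ is smoothing as well.
\end{proof}

\subsection{Reduction to the unobserved part}
For $f$ supported in $-\delta\le t\le0$, set
\[
Kf=\one_{t>T_*}Bf .
\]
It is important that the next estimate has no error of size $\cR(u)\|F_-\|$. Such an error would spoil the power of the logarithm.

\begin{lemma}\label{lem_main}
For every solution of finite energy, $\|F_-\|^2\le\|KF_-\|^2+C\cR(u)^2$.
\end{lemma}

\begin{proof}
Write $\cR=\cR(u)$. Let $\Psi$ be a \PDO\ as in Lemma~\ref{lem_loc}(a), with principal symbol $(1-\chi^2)^{1/2}$. By \eqref{trace}, \eqref{seen} and Lemmas~\ref{lem_loc} and \ref{lem_GO},
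\begin{equation}\label{list}
\|F_+\|+\|F\|_{H^{-1/2}}+\|\Psi F\|+\|\one_{t<T_*}B_1F\|\le C\cR .
\end{equation}

We first replace $B_1$ by $B$. Denote the time variable of $F$ by $s$, and consider
\[
A=B_1^*(T_*-t)B_1+s+\Psi^*\Psi .
\]
The weight $T_*-t$ is positive only for $t<T_*$, and the weight $s$ only for $s>0$. So \eqref{list} gives $(AF,F)\le C\cR^2$. Under \eqref{can}, $T_*-t=q-s$. By Egorov's theorem, $A$ is a \PDO\ of order $0$ with principal symbol
\[
\chi^2\rho\,(q-s)+s+1-\chi^2=\chi^2\big(\rho q+s(1-\rho)\big)+(1-\chi^2)(1+s).
\]
For $|s|\le2\delta$, this is at least $\chi^2q/2$. On the other hand, $(B_1-B)^*(B_1-B)$ has principal symbol $\chi^2(\rho^{1/2}-1)^2\le C\chi^2q$. By the sharp G\aa rding inequality \cite[Theorem 18.1.14]{H},
\[
\|(B_1-B)F\|^2\le C(AF,F)+C\|F\|_{H^{-1/2}}^2\le C\cR^2 .
\]
Since $F_-=F-F_+$, it follows from this and \eqref{list} that
\[
\|F_-\|_{H^{-1/2}}+\|\Psi F_-\|+\|\one_{t<T_*}BF_-\|\le C\cR .
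\]
Finally, $\mathrm{Id}-B^*B-\Psi^*\Psi$ has order $-1$. Therefore,
\[
\|F_-\|^2\le\|KF_-\|^2+\|\one_{t<T_*}BF_-\|^2+\|\Psi F_-\|^2+C\|F_-\|_{H^{-1/2}}^2 ,
\]
which proves the lemma.
\end{proof}

\subsection{The norm of $K$}
We adapt Schur's proof of Hilbert's inequality. The squared logarithm below is the same effect as in the norm of a truncated Hilbert matrix \cite{dBW}.

\begin{lemma}\label{lem_schur}
If $W$, and then $\delta$, are chosen small enough, there is $c>0$ such that
\[
\|Kf\|^2\le\|f\|^2-c\Big\|\frac f{\log|t|}\Big\|^2 .
\]
If no critical ray is both odd and degenerate, then in addition $\|K\|<1$.
\end{lemma}

\begin{proof}
Denote the input time by $-s$ and the output time by $T_*+t$, with $s,t>0$. The argument of $\zeta b_\mu$ in \eqref{B} becomes
\[
z=t+s+q(x,y)>0 ,
\]
so we can use \eqref{b}. The kernel of $K$ vanishes unless $z<\delta$ and $(x,y)\in W_o$, where $W_o$ is the part of $W$ on which $m+\mu$ is odd. There, its absolute value is at most $(K_1K_2)^{1/2}$, where
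\[
K_1=c_m\kappa\,(\det q_{xx})^{1/2}z^{-1-m/2},\qquad
K_2=c_m\kappa\,(\det q_{yy})^{1/2}z^{-1-m/2}.
\]
We set $K_1=K_2=0$ elsewhere. By Lemma~\ref{lem_kappa}, $\kappa\le\kappa_1+Cz^{1/3}$ on $W_o$, with $\kappa_1=1$. If no critical ray is both odd and degenerate, we shrink $W$ so that this holds with some $\kappa_1<1$. The constants $C$ in this proof do not depend on $\delta$.

We integrate $K_2$ in $y$ first. Recall that $\cD$ is the graph of a homeomorphism. If $W$ is small, then for each $x$ the slice $\{y:(x,y)\in W\}$ has small diameter, and $\partial_yq$ is small on it. It therefore lies in a ball on which $q(x,\cdot)$ is non-negative, is uniformly convex, and has an interior minimum $q_0(x)\ge0$. By the Morse lemma, there are coordinates $w$ on this ball in which
\[
q=q_0(x)+|w|^2/2,\qquad(\det q_{yy})^{1/2}dy=(1+O(|w|))\,dw ,
\]
uniformly in $x$. We have $|w|\le Cz^{1/3}$ and $z\ge t+s+|w|^2/2$. Hence \eqref{carl} gives
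\begin{equation}\label{row}
\int K_2\,dy\le k(t+s),\qquad k(r):=\frac{\kappa_1}{\pi r}+\frac C{r^{2/3}} .
\end{equation}
In the same way, $\int K_1\,dx\le k(t+s)$.

For a positive function $p$ on $(0,\delta)$, set
\[
\omega(s)=\frac1{p(s)}\int_0^\delta k(t+s)p(t)\,dt .
\]
Split $(K_1K_2)^{1/2}$ as $(K_1p(t)/p(s))^{1/2}(K_2p(s)/p(t))^{1/2}$ and apply the Cauchy--Schwarz inequality. We get
\begin{equation}\label{CS}
|(Kf,h)|^2\le\iint\omega(s)|f|^2\,ds\,dy\,\iint\omega(t)|h|^2\,dt\,dx .
\end{equation}
To estimate $\omega$, substitute $t=se^v$. Note that $d\mathsf P=dv/(2\pi\cosh(v/2))$ is a probability measure on $\R$.

For $p(t)=t^{-1/2}$ we obtain $\omega\le\kappa_1+C\delta^{1/3}$. This proves the last statement.

Now take $p(t)=t^{-1/2}|\log t|^{1/2}$ and write $\ell=|\log s|$. Then
\[
\omega(s)\le\int(1-v/\ell)_+^{1/2}\,d\mathsf P+Cs^{1/3}\int\frac{e^{v/2}(1+|v|)^{1/2}}{(1+e^v)^{2/3}}\,dv .
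\]
The last integral converges. The measure $\mathsf P$ is even, and for $|a|\le1$ we have $(1-a)^{1/2}+(1+a)^{1/2}\le2-a^2/4$. So the first integral is at most $1-2c\ell^{-2}+Ce^{-\ell/4}$, with an absolute constant $c>0$. For small $\delta$, we conclude that $\omega(s)\le1-c\ell^{-2}$. Taking the supremum over $\|h\|=1$ in \eqref{CS} completes the proof.
\end{proof}

\section{Waves that escape observation}\label{sec_fail}
We prove Theorem~\ref{thm_main}(c). Let $(x_0,y_0)$ be the ends of the ray in the statement. Let $\lambda=\eps^{-1/2}$ be large, and put $L=\log\lambda$.

\subsection{The time profile}
Fix a real function $0\ne\beta\in C_0^\infty(9/10,11/10)$, and define $f$ by
\[
\hat f(\tau)=|\tau|^{-1/2}e^{i\pi\sgn\tau/4}\,\beta\big(L^{-1}\log|\tau|\big).
\]
Then $\|f\|=cL^{1/2}$ and $\hat f(-\tau)=-i\sgn\tau\,\hat f(\tau)$. Thus the Hilbert transform of $f$ is, up to a sign, its mirror image.

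The function $f$ is concentrated in $t<0$. Indeed, let
\[
\Phi(z)=\int_0^z\xi^{-1/2}\cos(\xi+\pi/4)\,d\xi .
\]
The Fresnel integrals give $\Phi(\infty)=0$, so $|\Phi(z)|\le C\min(z^{1/2},z^{-1/2})$. For $t>0$, substitute $z=\tau t$ in the inverse Fourier transform and integrate by parts:
\[
f(t)=-\frac1{\pi L\sqrt t}\int_0^\infty\Phi(z)\,\beta'\Big(\frac{\log z-\log t}L\Big)\frac{dz}z .
\]
By Minkowski's inequality, $\|f\|_{L^2(0,\infty)}\le CL^{-1/2}$. Also, $|f|\le\|\hat f\|_{L^1}\le C\lambda^{11/20}$, and $\eps^{1/2}=\lambda^{-1}$. Hence
\begin{equation}\label{leak}
\|f\|_{L^2(-\eps,\infty)}\le CL^{-1/2}.
\end{equation}

\subsection{The transversal profile}
The ray is degenerate, so the matrix $A$ in the proof of Lemma~\ref{lem_kappa} is orthogonal. We can therefore choose coordinates on $\bM$, centered at $x_0$ and at $y_0$, in which
\[
q(x,y)=\tfrac12|x-y|^2+O(|x|^3+|y|^3).
\]
Fix a non-zero $\psi\in C_0^\infty(\R^m)$ supported in the unit ball, and set
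\[
\sigma=\lambda^{-2/5},\qquad\psi_\sigma(y)=\sigma^{-m/2}\psi(y/\sigma),\qquad F_\lambda=f(t)\psi_\sigma(y).
\]
On the support of $\hat f$, the parameter $k=\tau\sigma^2$ satisfies
\[
|k|\ge\lambda^{1/10},\qquad|k|\sigma\le\lambda^{-1/10}.
\]
The Fourier transforms of $\zeta b_\mu$ and $b_\mu$ differ by $O(|\tau|^{-\infty})$. Up to this error, the Fourier transform in $t$ of $B_1F_\lambda$ at $x=\sigma x'$ is
\[
\hat f(\tau)e^{-i\tau T_*}e^{i\pi(m+2\mu)\sgn\tau/4}\,\sigma^{-m/2}\Big(\frac{|k|}{2\pi}\Big)^{m/2}
\int e^{ikq_\sigma(x',y')}a(\sigma x',\sigma y')\psi(y')\,dy' .
\]
Here $a$ is smooth and real, and $q_\sigma(x',y')=\sigma^{-2}q(\sigma x',\sigma y')$.

Fix $R$ large. For $|x'|\le R$, the amplitude $e^{ik(q_\sigma-|x'-y'|^2/2)}a\psi$ equals $a(0,0)\psi+O(\lambda^{-1/10})$, with all derivatives. By stationary phase, the integral is
\[
(2\pi/|k|)^{m/2}e^{i\pi m\sgn\tau/4}\big(a(0,0)\psi(x')+O(\lambda^{-1/10})\big).
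\]
For $|x'|>R$, we have $|\partial_{y'}q_\sigma|\ge c|x'|$ on the support of the amplitude, because $(x,y)\mapsto(y,\partial_yq)$ is a diffeomorphism of $W$. Integrating by parts, we see that the integral is $O(|kx'|^{-\infty})$ there.

The total phase factor is $e^{i\pi(m+\mu)\sgn\tau/2}$. Since the ray is odd, it equals $\pm i\sgn\tau$. By Plancherel's theorem,
\begin{equation}\label{mirror}
B_1F_\lambda=\pm a(0,0)\,f(T_*-t)\psi_\sigma(x)+O_{L^2}\big(\lambda^{-1/10}L^{1/2}\big).
\end{equation}

\subsection{End of the proof}
Take $Q$ as in Lemma~\ref{lem_GO}(b), with symbol $1$ near $(0,y_0;\pm1,0)$. The functions $t$, $y$ and $\eta/|(\tau,\eta)|$ have no common zero on the microsupport of $\mathrm{Id}-Q$. Therefore,
\[
\|F_\lambda-QF_\lambda\|\le C\big(\|tF_\lambda\|+\|yF_\lambda\|+\|\partial_yF_\lambda\|_{H^{-1}}+\|F_\lambda\|_{H^{-1}}\big)\le C\lambda^{-2/5}L^{1/2}.
\]
We used that $|\tau|\ge\lambda^{9/10}$ on the support of $\hat f$, and that $\|tf\|\le C\|\hat f'\|\le C\lambda^{-9/10}$. Let $u$ be the solution which Lemma~\ref{lem_GO}(b) associates with $F_\lambda$. By \eqref{mirror}, on $(-\delta,T_*+\delta)\times\Gamma$,
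\[
Nu=f(t)\psi_\sigma(y)\pm a(0,0)f(T_*-t)\psi_\sigma(x)+O_{L^2}\big(\lambda^{-1/10}L^{1/2}\big).
\]
On $|t|<\delta$, the first term dominates, so \eqref{trace} gives $\|u\|_0\ge cL^{1/2}$. By \eqref{leak},
\[
\|Nu\|_{L^2((-\eps,T_*)\times\Gamma)}\le CL^{-1/2}.
\]
Hence $\cC(T_*+\eps)\ge cL=(c/2)\log(1/\eps)$. Since $\cC$ is non-increasing, $\cC(T_*)=\infty$. This completes the proof of Theorem~\ref{thm_main}.\qed

\section{Complete and partial data}

\subsection{Complete data}
Recall that $(M,g)$ is \emph{simple} if $\bM$ is strictly convex and any two points are joined by a unique geodesic, depending smoothly on them. Strictly convex domains in $\R^n$, in the sense of positive principal curvatures, are examples. A \emph{diameter} is a geodesic of maximal length. It is degenerate if the Hessian of the distance function on $\bM\times\bM$ has rank $n-1$ at its ends.

\begin{theorem}\label{thm_full}
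Let $(M,g)$ be simple, with diameter $D$, and let $\Gamma=\bM$. The wave equation is exactly controllable in time $D$ if and only if $n$ is odd or no diameter is degenerate. Otherwise,
\[
c\log(1/\eps)\le\cC(D+\eps)\le C\log(1/\eps)\qquad\text{for small }\eps>0 .
\]
In both cases, every state in $H^\alpha\times H^{\alpha-1}$, $0<\alpha<1/2$, can be steered to rest in time $D$.

For a domain in $\R^n$, let $S_1$, $S_2$ be the shape operators at the ends of a diameter, acting on the hyperplane orthogonal to it. That diameter is degenerate if and only if
\begin{equation}\label{radii}
S_1^{-1}+S_2^{-1}=D\,\mathrm{Id}.
\end{equation}
\end{theorem}

\begin{proof}
By strict convexity, a ray is seen whenever it is over $\bM$. So $T_*=D$, and the critical rays are the diameters. They are transversal to $\bM$ and have no reflections or conjugate points. Thus they are regular, with $\mu=0$, and they are odd exactly when $n$ is even. Now apply Theorem~\ref{thm_main}.

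In the Euclidean case, use the orthogonal hyperplane as a chart at both ends. Then
\[
q(x,y)=\tfrac12\langle S_1x,x\rangle+\tfrac12\langle S_2y,y\rangle-\frac{|x-y|^2}{2D}+O(|x|^3+|y|^3).
\]
The Hessian has rank $m$ if and only if $q_{xx}=q_{xy}q_{yy}^{-1}q_{yx}$. This reads $(DS_1-\mathrm{Id})(DS_2-\mathrm{Id})=\mathrm{Id}$, which is \eqref{radii}.
\end{proof}

\begin{remark}
Consider an ellipsoid with semi-axes $a_1\ge\dots\ge a_n$. At the ends of a longest axis, the radii of curvature are $a_j^2/a_1$, $j\ge2$. So the only ellipsoids which are not controllable in the critical time are the balls of even dimension. In a domain of constant width, $q$ vanishes on a submanifold of dimension $m$, and all diameters are degenerate.
\end{remark}

\begin{remark}
For the unit ball, the role of the parity can already be seen on radial solutions, and we claim no novelty for that case, compare with \cite{AI,AIR,Il,Jo}. The radial frequencies are $\pm\pi(j+(n-3)/4)+o(1)$. For even $n$, this is the limit case of Kadec's $1/4$ theorem.
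\end{remark}

\subsection{Partial data}
With reflections, the dimension alone no longer decides the parity. Let $M$ be the unit ball in $\R^n$, and let $\Gamma$ be the complement in $\bM$ of a closed spherical cap of angular radius $0<\vartheta<2/3$. We claim that $T_*=4$, and that $\cC(4)<\infty$ in every dimension.

Each ray lies in a plane through the center, and this plane meets the cap in an arc of length at most $2\vartheta$. A gliding ray is unseen for a time at most $2\vartheta$. Let an unseen piece of a ray have $j\ge2$ intermediate reflections, at consecutive angular distance $\theta$. Then $(j-1)\theta\le2\vartheta$, so its length is at most $(j+1)\theta\le6\vartheta<4$. A piece with at most one reflection has length at most $4$, with equality only for a diameter traversed twice. So $T_*=4$, and the critical rays are the double diameters reflected in the cap. For all of them, $d\le4$ nearby.

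Along such a ray, the normal Jacobi fields vanishing at $t=0$ have amplitude proportional to $t$ for $t\le2$, and to $8-3t$ for $2\le t\le4$. Hence the ends are not conjugate, and there is one conjugate point, of multiplicity $m$, at $t=8/3$. All critical rays are regular, and $m+\mu=2m$ is even. The claim follows from Theorem~\ref{thm_main}(b). In particular, the disc is not controllable in its critical time from the whole circle, but it is controllable in the new critical time once a short arc is removed.

\end{document}
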